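\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\I}{\mathrm{i}}
\newcommand{\ez}{\mathrm{e}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fb}{\mathfrak{b}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\title{The semiclassical Boltzmann equation for Bloch electrons from many-body quantum dynamics}
\author{Claude}
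\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study lattice fermions at positive density whose one-particle Hamiltonian is the quantization of a matrix-valued symbol. They move in slowly varying electric and magnetic fields and are weakly coupled to boson reservoirs at every site. We prove that in the kinetic limit the occupation of the Bloch bands obeys the semiclassical transport equation with Bloch's nonlinear collision term, Pauli factors included. The initial state need not be quasi-free or clustering. If all collision rates are positive, the convergence is uniform over all times. As consequences we obtain relaxation to the Fermi--Dirac distribution from arbitrary initial states, and Ohm's law with the conductivity of the semiclassical model, the limit of infinite time being taken first. The main step is a rigidity theorem: under a non-resonance condition on the bands, the four-point function of every translation invariant stationary state of a free Fermi gas is that of a mixture of quasi-free states.
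\end{abstract}

\tableofcontents

\section{Introduction}

The conductivity of a metal is computed from the semiclassical model. An electron in the state $z=(a,k)$, with band index $a$, quasi-momentum $k$ and energy $e(z)=e_a(k)$, follows a classical flow driven by the fields $E$ and $B$. From time to time a lattice vibration scatters it into another state, provided that state is empty. The occupation number $f(\tau,r,z)\in[0,1]$ should then satisfy the equation going back to Bloch \cite{Bloch},
\begin{equation}\label{boltz}
\partial_\tau f+\nabla e\cdot\nabla_r f+(E+B\nabla e)\cdot\nabla_k f=\cQ(f),
\end{equation}
\[
\cQ(f)(z)=\int\Big[w(z',z)f(z')\big(1-f(z)\big)-w(z,z')f(z)\big(1-f(z')\big)\Big]\D z'.
\]

The left side of \eqref{boltz} is well understood. Stiepan and Teufel \cite{ST} associate a classical Hamiltonian system with an isolated eigenvalue of an operator-valued symbol. They prove an Egorov theorem on bounded time intervals and a formula for equilibrium expectations, both with errors of order $\epsi^2$, and they apply these to the magnetization and to the Hall current of filled bands. There the electrons are independent and the Fermi--Dirac distribution is an input. The current in a partially filled band is a different matter. It is determined by the right side of \eqref{boltz}, and it is needed at infinite time. This is a many-body problem: the factors $1-f$ make the equation nonlinear, and no closed one-particle dynamics lies behind it.

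In this paper we derive \eqref{boltz} from a Hamiltonian model. The electrons live on a periodic lattice of side $1/\epsi$, their number is of order $\epsi^{-d}$, and the fields have strength $\epsi$. Each site is coupled with strength $\sqrt\epsi$ to its own boson reservoirs. To a function $u(r,z)$ corresponds a macroscopic observable $\cN(u)$, which measures $(u,f):=\int uf\,\D r\,\D z$. The precise setting is given in Section~\ref{sec:mb}. Our two main statements are the following.\\[2mm]
\noindent{\bf Kinetic limit} (cf.\ Theorem~\ref{thm:kin})\\
If initially each $\cN(u)$ converges in mean square to $(u,f_0)$, then at time $\tau/\epsi$ it converges in mean square to $(u,f(\tau))$, where $f$ solves \eqref{boltz} with the rates $w$ of the golden rule. If $w>0$, the convergence is uniform in $\tau\in[0,\infty)$.\\[2mm]
\noindent{\bf Steady state} (cf.\ Theorem~\ref{thm:steady})\\
Let $w>0$. From \emph{any} initial state of the electrons with density $\bar n$, the macroscopic observables approach the values given by the unique stationary solution of \eqref{boltz} with that density, and keep them at all later times, up to errors that vanish with $\epsi$.\\[2mm]
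For thermal reservoirs this gives the Fermi--Dirac distribution when $E$ is a gradient, and Ohm's law when $E$ is constant (Section~\ref{sec:ohm}).

The proof uses no diagrammatic expansion. The reservoirs can be eliminated to leading order by an exact commutation formula. This expresses the change of a two-point function through four-point functions, and the difficulty is to close this equation. We do not propagate Wick's rule from the initial time. Instead we show that the free motion between collisions enforces it. Locally the state is almost stationary for the free dynamics, and Theorem~\ref{thm:rigid} shows that in such states a product of three fermion operators has no connected part on the one-particle mass shell. The anticommutation relations take the place of the clustering hypothesis that such statements usually require.

The scope of the result should be stated plainly. We obtain the leading order, without a rate. The Berry curvature and magnetic moment terms of \cite{ST} are of relative order $\epsi$, and we do not derive them in the presence of collisions. The reservoirs are local and have rapidly decaying correlations, so they are not propagating phonons. The electrons interact through the reservoirs only.

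Section~\ref{sec:mb} defines the model and eliminates the reservoirs. Section~\ref{sec:clas} treats the kinetic equation, and Section~\ref{sec:rigid} the stationary states of the free gas. The main theorems are proved in Section~\ref{sec:sc}. Related work is discussed in Section~\ref{sec:lit} and the conductivity in Section~\ref{sec:ohm}. The appendix contains an averaging lemma.

\section{The many-body system}\label{sec:mb}

\subsection{General setting and precise assumptions}

Let $d,N\ge1$, $\epsi=1/L$ with $L\in\mathbb N$, and $\Lambda=(\Z/L\Z)^d$. Macroscopic positions $r=\epsi x$ lie in $\T=\R^d/\Z^d$. Quasi-momenta lie in $\BZ=\R^d/2\pi\Z^d$, with normalized measure $\D k$. On $Z=\{1,\dots,N\}\times\BZ$ we use $\int\D z=\sum_a\int\D k$.\smallskip

\noindent{\bf Assumption 1.} {\em The symbol $H(k)=\sum_nH_n\ez^{\I n\cdot k}$ is a trigonometric polynomial with values in the Hermitian $N\times N$ matrices. For each $k$ its eigenvalues $e_a(k)$ are simple. For all $a,b$ and $q\in\BZ$ the functions
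\begin{equation}\label{nonres}
k\mapsto e_a(k)+e_b(q-k),\qquad k\mapsto e_a(k+q)-e_b(k)
\end{equation}
are not constant, except for the second one when $a=b$ and $q=0$.}\smallskip

The $e_a$ and the eigenprojections $\pi_a$ are real analytic. The bands may overlap in energy, and their line bundles need not be trivial. Assumption~1 implies that $v\cdot\nabla e_a$ is not constant for any $v\in\R^d\setminus\{0\}$. An example is $e(k)=\sum_i(\cos k_i+\eta\cos2k_i)$ with $\eta\neq0$. The case $\eta=0$ is excluded. There $e(k)+e(q-k)=0$ for $q=(\pi,\dots,\pi)$, so that the free gas has stationary pair condensates.\smallskip

\noindent{\bf Assumption 2.} {\em $E$ is a smooth closed $1$-form and $B$ a smooth closed $2$-form on $\T$.}\smallskip

We regard $E$ as a vector and $B$ as a skew matrix. Constant fields are allowed. After adding a constant of size $\Or(\epsi)$ to $B$, the form $\epsi B(\epsi x)$ on $\R^d/L\Z^d$ has fluxes in $2\pi\Z$. It is then the curvature of a unitary connection with local potentials $\mathsf A_0$. Put $\mathsf A_t=\mathsf A_0-t\epsi E(\epsi x)$ and, on $\ell^2(\Lambda)$,
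\[
(T_n\psi)(x)=\exp\Big(-\I\int_x^{x+n}\mathsf A_t\Big)\psi(x+n),\qquad n\in\Z^d,
\]
with the integral along the straight segment. Then $T_n^*=T_{-n}$ and, by Stokes' theorem,
\begin{equation}\label{TT}
\begin{aligned}
T_mT_n&=\big(1-\tfrac{\I\epsi}2\,m\cdot B(\epsi x)n+\Or(\epsi^2)\big)T_{m+n},\\
\partial_tT_n&=\big(\I\epsi\,E(\epsi x)\cdot n+\Or(\epsi^2)\big)T_n .
\end{aligned}
\end{equation}
The errors are uniform in $t$ and polynomially bounded in $m,n$. A smooth matrix-valued symbol $A(r,k)=\sum_nA_n(r)\ez^{\I n\cdot k}$ is quantized on $\ell^2(\Lambda,\C^N)$ by
\[
\Op(A)=\sum_nA_n\big(\epsi(x+\tfrac n2)\big)T_n .
\]
On the fermionic Fock space over $\ell^2(\Lambda,\C^N)$, with annihilation operators $c_x$ having $N$ components, we set
\[
H_{\rm el}(t)=\dG(\Op H),\qquad \cN(A)=\epsi^d\,\dG(\Op A).
\]
A smooth function $u$ on $\T\times Z$ is identified with the symbol $\sum_au(r,a,k)\pi_a(k)$. This defines $\cN(u)$. In particular $\cN(1)$ is the number of electrons per site.\smallskip

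\noindent{\bf Assumption 3.} {\em $W_1,\dots,W_J$ are Hermitian $N\times N$ matrices and $g$ is a Schwartz function on $\R$.}\smallskip

To each $y=(x,j)\in\Lambda\times\{1,\dots,J\}$ we attach a boson field with one-particle space $L^2(\R,\D\nu)$ and one-particle energy $\nu$. Let $\fb_y$ annihilate the mode $g$ of this field. The full Hamiltonian is
\begin{equation}\label{Htot}
H_{\rm el}(t)+\sum_y\dG_y(\nu)+\sqrt\epsi\sum_yV_y\,(\fb_y+\fb_y^*),\qquad V_y=c_x^*W_jc_x .
\end{equation}
Its propagator $U(t,s)$ is given by the Dyson series, which converges on vectors of finite boson number. Initially the bosons are in the vacuum and the electrons are in an arbitrary state. Adding an auxiliary tensor factor, we may take this state to be pure. We write $\Psi_t$ for the state at time $t\ge0$ and $\langle\,\cdot\,\rangle_t$ for expectations in it. Put
\[
\zeta(t)=\int|g(\nu)|^2\ez^{-\I\nu t}\D\nu,\qquad G(\nu)=\int\zeta(t)\ez^{\I\nu t}\D t=2\pi|g(\nu)|^2 .
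\]
Reservoirs of oscillators at inverse temperature $\beta$ take exactly this form in the Araki--Woods representation \cite{AW}, with
\begin{equation}\label{kms}
G(-\nu)=\ez^{-\beta\nu}G(\nu).
\end{equation}
We need \eqref{kms} only in Section~\ref{sec:ohm}. The collision rate from $z=(a,k)$ to $z'=(b,k')$ is
\begin{equation}\label{rate}
w(z,z')=G\big(e(z)-e(z')\big)\sum_j\tr\big(\pi_a(k)W_j\pi_b(k')W_j\big).
\end{equation}
It is strictly positive if, for instance, $G>0$ and the $W_j$ span the Hermitian matrices.

\subsection{Key formulas}

For an observable $O(t)$ of the electrons let $\delta O=\partial_tO+\I[H_{\rm el},O]$. From \eqref{TT} we get $\Op(A)\Op(A')=\Op(AA')+\Or(\epsi)$. Since $\|\epsi^d\dG(X)\|\le N\|X\|$, we also get
\begin{equation}\label{macro}
\|\cN(A)\|\le C,\qquad\|[\cN(A),\cN(A')]\|\le C\epsi^d .
\end{equation}
Keeping the first order terms in \eqref{TT} gives
\begin{equation}\label{moyal}
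\delta\cN(A)=\cN(\I[H,A])+\epsi\,\cN(\mathcal DA)+\Or(\epsi^2),
\end{equation}
\[
\mathcal DA=E\cdot\nabla_kA+\tfrac12\sum_j\Big[\partial_{k_j}H,\ \partial_{r_j}A+\sum_iB_{ij}\partial_{k_i}A\Big]_+ .
\]
If $A$ is the symbol of a function $u$, then $[H,A]=0$ and
\begin{equation}\label{diag}
\tr(\pi_a\mathcal DA)=(X\cdot\nabla u)(r,a,k),\qquad X:=(\nabla e,\ E+B\nabla e).
\end{equation}
Indeed, $\pi_a(\partial A)\pi_a=(\partial u_a)\pi_a$, and $\pi_a(\partial_{k_i}A)\pi_b=(u_b-u_a)\Gamma_i^{ab}$ for $b\ne a$, where $\Gamma_i^{ab}=\pi_a(\partial_{k_i}\pi_b)\pi_b$. The same holds for $H$. The terms with $b\ne a$ are therefore multiples of $\sum_{i,j}B_{ij}\operatorname{Re}\tr(\Gamma_j^{ab}\Gamma_i^{ab*})=0$.

We compare the system locally with the free gas on $\Z^d$ without fields. Let $\fA$ be the CAR algebra over $\ell^2(\Z^d,\C^N)$, with translations $\theta_x$ and with the dynamics $\alpha_t=\ez^{t\delta_0}$ generated by $H(k)$. Let $\fA_\infty$ consist of the number conserving polynomials in the $c_n,c_n^*$ with rapidly decreasing coefficients. It is invariant under $\alpha_t$, and the seminorms of the coefficients of $\alpha_t(O)$ grow polynomially in $t$. Define $\iota_x(O)$ by substituting $(T_nc)_x$ for $c_n$ in the normal ordered form of $O$. For $O$ supported in a fixed box and $L$ large this is a $*$-homomorphism. In general it is multiplicative up to $\Or(\epsi^\infty)$. By \eqref{TT}, for $O\in\fA_\infty$,
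\begin{equation}\label{local}
\begin{gathered}
\iota_x(\theta_mO)=\iota_{x+m}(O)+\Or(\epsi),\qquad\delta\iota_x(O)=\iota_x(\delta_0O)+\Or(\epsi),\\
\sum_y\|[V_y,\iota_x(O)]\|\le C,\qquad\|[\cN(A),\iota_x(O)]\|\le C\epsi^d .
\end{gathered}
\end{equation}
The constants are bounded by seminorms of $O$ and are polynomial in $m$.

For a symbol $A(k)$ put $\rho(A)=\sum_nc_0^*A_nc_n$ and $\rho_x(A)=\iota_x(\rho(A))$. Then $\cN(\varphi A)=\epsi^d\sum_x\varphi(\epsi x)\rho_x(A)+\Or(\epsi)$ for smooth $\varphi(r)$. Fix a smooth even function $0\le\chi\le1$ on $\R^d$ that equals $1$ for $|q|\le1$ and $0$ for $|q|\ge2$. For $\ell\ge1$ let $\chi_\ell(m)=\int_\BZ\chi(\ell q)\ez^{-\I q\cdot m}\D q$, so that $\sum_m|\chi_\ell(m)|\le C$ and $|\chi_\ell|\le C\ell^{-d}$. We use the block averages
\[
\rho^\ell(A)=\sum_m\chi_\ell(m)\theta_m\rho(A),\qquad
\rho^\ell_x(A)=\sum_m\chi_\ell(m)\rho_{x+m}(A).
\]
With $\hat\rho_q(A)=\epsi^d\sum_x\ez^{-\I q\cdot x}\rho_x(A)$ and $q\in2\pi\epsi\Z^d$ modulo $2\pi$, we have
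\begin{equation}\label{fourier}
\rho^\ell_x(A)=\sum_q\chi(\ell q)\ez^{\I q\cdot x}\hat\rho_q(A).
\end{equation}

\subsection{Elimination of the reservoirs}

Let $V_j=c_0^*W_jc_0\in\fA_\infty$ and $D_j=\int_0^\infty\zeta(s)\alpha_{-s}(V_j)\,\D s\in\fA_\infty$.

\begin{prop}\label{prop:bath}
Let $O(t)$ be a self-adjoint observable of the electrons. Uniformly in $t\ge0$, in $\epsi$ and in the initial state,
\begin{equation}\label{apriori}
\Big|\frac{\D}{\D t}\langle O\rangle_t-\langle\delta O\rangle_t\Big|\le C\epsi\sum_y\|[V_y,O]\Psi_t\|,
\end{equation}
and
\begin{equation}\label{born}
\begin{aligned}
\frac{\D}{\D t}\langle O\rangle_t=\langle\delta O\rangle_t&+2\epsi\sum_{y=(x,j)}\operatorname{Re}\big\langle[V_y,O]\,\iota_x(D_j)\big\rangle_t\\
&+\Or\Big(\Big(\epsi^{3/2}+\frac{\epsi}{1+t}\Big)\sum_y\|[V_y,O]\|\Big).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
The Heisenberg equation reads
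\begin{equation}\label{heis}
\frac{\D}{\D t}\langle O\rangle_t=\langle\delta O\rangle_t+2\sqrt\epsi\sum_y\operatorname{Re}\big\langle\I[V_y,O]\Psi_t,\ \fb_y\Psi_t\big\rangle .
\end{equation}
Let $\fb_y^{s}$ annihilate the mode $\ez^{\I\nu(t-s)}g$. Differentiating $U(t,s)\fb_y^s\Psi_s$ in $s$ and using $\fb_y^0\Psi_0=0$ gives the pull-through formula
\begin{equation}\label{pull}
\fb_y\Psi_t=-\I\sqrt\epsi\int_0^t\zeta(t-s)\,U(t,s)V_y\Psi_s\,\D s .
\end{equation}
Hence $\|\fb_y\Psi_t\|\le C\sqrt\epsi$, which proves \eqref{apriori}. Also $\|(\fb_y+\fb_y^*)\Psi_t\|\le C$, by the commutation relations.

Next differentiate $U(t,s')\,\iota_x(\alpha_{s-s'}V_j)\Psi_{s'}$ in $s'\in[s,t]$. By \eqref{local} the terms coming from the free motion cancel up to $\Or(\epsi)$. The coupling contributes
\[
\I\sqrt\epsi\,U(t,s')\sum_{y'}\big[V_{y'},\iota_x(\alpha_{s-s'}V_j)\big](\fb_{y'}+\fb_{y'}^*)\Psi_{s'},
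\]
which is $\Or(\sqrt\epsi)$. Both bounds grow polynomially in $s'-s$. Thus, for some $p$,
\[
U(t,s)V_y\Psi_s=\iota_x(\alpha_{s-t}V_j)\Psi_t+\Or\big(\sqrt\epsi\,(1+t-s)^p\big).
\]
Since $\zeta$ decreases rapidly, \eqref{pull} becomes
\[
\fb_y\Psi_t=-\I\sqrt\epsi\,\iota_x(D_j)\Psi_t+\Or\big(\epsi+\sqrt\epsi/(1+t)\big).
\]
Inserting this in \eqref{heis} gives \eqref{born}.
\end{proof}

\section{The classical kinetic system}\label{sec:clas}

Let $\cP$ be the set of measurable $f:\T\times Z\to[0,1]$. It is compact and metrizable in the weak-$*$ topology. A \emph{solution} of \eqref{boltz} is a weak-$*$ continuous curve in $\cP$ that satisfies
\[
\frac{\D}{\D\tau}(u,f)=(X\cdot\nabla u,f)+(u,\cQ(f))
\]
for all smooth $u$, in the sense of distributions in $\tau$.

\begin{prop}\label{prop:kin}
For every $f_0\in\cP$ there is a unique solution $S_\tau f_0$. If $w>0$, then for each $\bar n\in[0,N]$ there is a unique stationary solution $f_*$ with $(1,f_*)=\bar n$, and
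\begin{equation}\label{relax}
\|S_\tau f_0-f_*\|_{L^1}\le C\ez^{-c\tau}\qquad\text{whenever }(1,f_0)=\bar n .
\end{equation}
\end{prop}

\begin{proof}
The field $X$ is smooth and divergence free, so solutions satisfy Duhamel's formula along its flow. The map $\cQ$ is Lipschitz on $\cP$ in $L^1$, which gives uniqueness. We have $\cQ(f)=(1-f)\cQ^+(f)-f\cQ^-(f)$ with bounded $\cQ^\pm(f)\ge0$. Freezing $\cQ^\pm$ gives a linear equation that preserves $\cP$, and Picard iteration gives existence.

Let $w>0$. The difference $v$ of two solutions, whose mean is $\bar f$, satisfies
\begin{equation}\label{lin}
\partial_\tau v+X\cdot\nabla v=\int\big[\tilde w(z',z)v(z')-\tilde w(z,z')v(z)\big]\D z',
\end{equation}
with $\tilde w(z,z')=w(z,z')(1-\bar f(z'))+w(z',z)\bar f(z')$. Thus $\min w\le\tilde w\le\max w$. Equation \eqref{lin} is the forward equation of a Markov process that follows the flow of $X$ and jumps in $z$. On bounded time intervals its transition probabilities dominate a multiple of those of the process that jumps at a constant rate to a uniformly distributed point of $Z$. We check Doeblin's condition for the latter.

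No function $v_0\cdot\nabla e_1$ with $v_0\neq0$ is constant. So there are $k_1,\dots,k_d$ such that the ranges of the Hessians $\nabla^2e_1(k_l)$ span $\R^d$. Consider $d$ successive flights in the first band, with durations $s_l\in[s,2s]$ and initial momenta $k_l'$ near $k_l$. Their total displacement is $\sum_ls_l\nabla e_1(k'_l)+\Or(s^2)$, where the error is also $\Or(s^2)$ in $C^1$ as a function of the $k'_l$. Fix $s$ small. Then this function is a submersion, and the law of the displacement dominates a multiple of Lebesgue measure on a ball of fixed radius around $\sum_ls_l\nabla e_1(k_l)$. This is uniform in the starting point and in the $s_l$. A finite convolution of such measures is bounded below on $\T$. One more jump makes $z$ uniform, and the remaining flight preserves Lebesgue measure. So at some fixed time the transition probability dominates a multiple of Lebesgue measure on $\T\times Z$. Therefore
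\begin{equation}\label{doeblin}
\|v(\tau)\|_{L^1}\le C\ez^{-c\tau}\|v(0)\|_{L^1}\qquad\text{if }(1,v(0))=0 .
\end{equation}
The constants are uniform for fields in a bounded set. The remaining claims follow from the contraction principle.
\end{proof}

\section{Stationary states of the free Fermi gas}\label{sec:rigid}

For $f:Z\to[0,1]$ let $\omega_f$ be the gauge invariant quasi-free state on $\fA$ whose one-particle density matrix is the Fourier multiplier $F(k)=\sum_af(a,k)\pi_a(k)$. For a matrix symbol $A(k)$ write $(A,F)=\int\tr(AF)\,\D k$.

\begin{theo}[\bf Rigidity]\label{thm:rigid}
Let Assumption~1 hold and let $\omega$ be a state on $\fA$ that is invariant under all $\theta_x$ and all $\alpha_t$. Then there is a probability measure $\PP$ on the functions $f:Z\to[0,1]$ with the following properties.
\begin{enumerate}
\item[(i)] In the GNS representation each $\rho^\ell(A)$ converges strongly, as $\ell\to\infty$, to a central element $M(A)$. The joint distribution of the $M(A)$ is that of the $(A,F)$ under $\PP$.
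\item[(ii)] $\omega(O)=\int\omega_f(O)\,\D\PP(f)$ for all $O\in\fA_\infty$ of degree at most four.
\end{enumerate}
\end{theo}

\begin{proof}
We use repeatedly that $\int\psi\,\ez^{\I t\phi}\D k\to0$ as $|t|\to\infty$ if $\psi\in L^1$ and $\phi$ is real analytic and not constant. This is the Riemann--Lebesgue lemma, because the image of $\psi\,\D k$ under $\phi$ is absolutely continuous.

Let $\Omega$ be the GNS vector. Let $\ez^{\I x\cdot P}$ and $\ez^{\I t\mathcal E}$ be the commuting unitaries that implement $\theta_x$ and $\alpha_t$ and fix $\Omega$. They extend $\theta_x$ and $\alpha_t$ to the weak closure of $\fA$. Let $\Pi_0$ be the projection onto $\{P=0\}$. All vectors $\varphi\in\ell^2(\Z^d,\C^N)$ below have smooth Fourier transforms $\hat\varphi$.

\emph{Step 1: macroscopic averages.} We have $\rho^\ell(A)\Omega=\chi(\ell P)\rho(A)\Omega\to\Pi_0\rho(A)\Omega$. The $\rho^\ell(A)$ are uniformly bounded, and their commutators with any element of $\fA$ tend to zero. So they converge strongly to a central, translation invariant $M(A)$. In the same way the spatial averages of $c^*(\varphi)c(\varphi')$ over large cubes converge to $M(|\hat\varphi\rangle\langle\hat\varphi'|)$. From $0\le c^*(\varphi)c(\varphi)\le\|\varphi\|^2$ we get $0\le M(A)\le\int\tr A\,\D k$ for positive definite $A$. Hence every character of the commutative $C^*$-algebra generated by the $M(A)$ has the form $M(A)\mapsto(A,F)$ with a matrix function $0\le F\le1$. Let $\PP$ be the law of $F$ in the state $\Omega$.

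If $A=\pi_aA\pi_b$ with $a\ne b$, then $\alpha_tM(A)=M(\ez^{\I t(e_a-e_b)}A)$. By stationarity,
\[
\|M(A)\Omega\|^2=\int\Big|\int\ez^{\I t(e_a-e_b)}\tr(AF)\,\D k\Big|^2\D\PP\longrightarrow0 .
\]
So $F$ commutes with $H$ almost surely. This proves (i), and (ii) in degree two.

\emph{Step 2: projection on the mass shell.} Let $c_i=c(\varphi_i)$ for $i=1,\dots,4$, and let $M_{ij}$ be the spatial average of $c_i^*c_j$. By linearity we may assume that each $\hat\varphi_i$ lies in a single band. Let $a$ be the band of $\varphi_1$. Put
\[
Y=c_2^*c_3c_4-M_{23}\,c_4+M_{24}\,c_3 .
\]
It suffices to prove $\langle c_1\Omega,Y\Omega\rangle=0$. Since $M_{ij}\Omega$ is translation invariant, this says that
\[
\omega(c_1^*c_2^*c_3c_4)=\langle\Omega,(M_{14}M_{23}-M_{13}M_{24})\Omega\rangle,
\]
which is Wick's rule averaged over $\PP$.

Let $h_t(x)=\int\ez^{-\I te_a(k)-\I k\cdot x}\D k$, so that $\|h_t\|_{\ell^2}=1$. Define a one-parameter group of linear maps by
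\[
\beta_t(O)=\sum_xh_t(x)\,\theta_x\alpha_{-t}(O).
\]
It fixes $c_1$. Moreover
\[
\beta_t(O)\Omega=\ez^{-\I t(e_a(P)+\mathcal E)}O\Omega,\qquad\beta_t(O)^*\Omega=\ez^{\I t(e_a(-P)-\mathcal E)}O^*\Omega .
\]
Both groups are unitary. With $\bar Y=S^{-1}\int_0^S\beta_t(Y)\,\D t$ we therefore have $\langle c_1\Omega,Y\Omega\rangle=\langle c_1\Omega,\bar Y\Omega\rangle$ and
\[
\|\bar Y\Omega\|^2\le\|\bar Y\Omega\|^2+\|\bar Y^*\Omega\|^2=\frac1{S^2}\int_0^S\!\!\int_0^S\Gamma(t-s)\,\D s\,\D t,
\]
where $\Gamma(t)=\langle\Omega,[Y^*,\beta_t(Y)]_+\Omega\rangle$. It remains to show that $\Gamma(t)\to0$ as $|t|\to\infty$.

\emph{Step 3: the anticommutator.} Let a prime denote the image under $\theta_x\alpha_{-t}$. Both $Y$ and $Y'$ are odd polynomials with central coefficients. When we move the factors of $Y'$ through those of $Y^*$, every remaining term contains one of the scalars
\[
\gamma_{22}=[c_2,c_2'^*]_+,\qquad\gamma_{ij}=[c_i^*,c_j']_+\quad(i,j\in\{3,4\}).
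\]
Collecting the terms with exactly one such scalar gives
\begin{equation}\label{anti}
[Y^*,Y']_+=\gamma_{22}\,Y_2^*Y_2'+\sum_{i,j\in\{3,4\}}\gamma_{ij}\,Y_i^*Y_j'+\text{rest},
\end{equation}
where
\[
Y_2=c_3c_4,\qquad Y_3=-(c_2^*c_4-M_{24}),\qquad Y_4=c_2^*c_3-M_{23}
\]
are the left derivatives of $Y$ with respect to its three generators. The rest is a finite sum of uniformly bounded operators, each multiplied by at least two of the $\gamma$'s. The subtractions in $Y$ were chosen so that
\begin{equation}\label{centered}
\Pi_0Y_3\Omega=\Pi_0Y_4\Omega=0 .
\end{equation}

Each $\gamma$ has the form $\int\psi(k)\ez^{\pm\I(k\cdot x+te_b(k))}\D k$ with a smooth $\psi$ and some band $b$. The sign is $-$ for $\gamma_{22}$ and $+$ otherwise. As a function of $x$ it is bounded in $\ell^2$, and by \eqref{nonres} and dominated convergence
\[
\|\gamma\|_{\ell^\infty}^4\le\|\gamma\|_{\ell^4}^4=\int\Big|\int\psi(k+q)\overline{\psi(k)}\,\ez^{\pm\I t(e_b(k+q)-e_b(k))}\D k\Big|^2\D q\longrightarrow0 .
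\]
The rest in \eqref{anti} contributes to $\Gamma(t)$ at most finitely many terms of size $C\|h_t\|_{\ell^2}\|\gamma\|_{\ell^2}\|\tilde\gamma\|_{\ell^\infty}$, and these tend to zero.

A term with one $\gamma$ contributes
\[
\big\langle Y_i\Omega,\ I_t(P)\,\ez^{-\I t\mathcal E}Y_j\Omega\big\rangle,\qquad I_t(q)=\sum_xh_t(x)\gamma_{ij}(x,t)\ez^{\I q\cdot x}.
\]
The function $I_t$ is uniformly bounded. For $i=j=2$ it equals $\int\psi(k)\ez^{-\I t(e_b(k)+e_a(q-k))}\D k$, which tends to zero for every $q$ by \eqref{nonres}. For $i,j\in\{3,4\}$ it equals $\int\psi(k)\ez^{\I t(e_b(k)-e_a(k+q))}\D k$, which tends to zero for $q\ne0$, and the point $q=0$ is removed by \eqref{centered}. In both cases $I_t(P)^*Y_i\Omega\to0$ by the spectral theorem. Hence $\Gamma(t)\to0$.
\end{proof}

\section{Semiclassical approximations}\label{sec:sc}

\subsection{Kinetic limit and steady state}

A sequence of initial states has the \emph{profile} $f_0\in\cP$ if $\langle(\cN(u)-(u,f_0))^2\rangle_0\to0$ for all smooth real $u$. In a gauge invariant quasi-free state the variance of $\cN(u)$ is $\Or(\epsi^d)$, so for such states this is a condition on the one-particle density matrices only.

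\begin{theo}[\bf Kinetic limit]\label{thm:kin}
Let Assumptions~1--3 hold and let the initial states have the profile $f_0$. Then for every smooth real $u$ and every $\Theta<\infty$,
\[
\lim_{\epsi\to0}\ \sup_{0\le\tau<\Theta}\Big\langle\big(\cN(u)-(u,S_\tau f_0)\big)^2\Big\rangle_{\tau/\epsi}=0 .
\]
If $w>0$, this holds also with $\Theta=\infty$.
\end{theo}

\begin{theo}[\bf Steady state]\label{thm:steady}
Let Assumptions~1--3 hold and let $w>0$. Take any initial states with $\langle(\cN(1)-\bar n)^2\rangle_0\to0$, and let $f_*$ be as in Proposition~\ref{prop:kin}. There are $C,c>0$, independent of these states, such that for every smooth real $u$ and every $\tau\ge0$,
\[
\limsup_{\epsi\to0}\ \sup_{t\ge\tau/\epsi}\Big\langle\big(\cN(u)-(u,f_*)\big)^2\Big\rangle_t\le C\|u\|_\infty^2\,\ez^{-c\tau}.
\]
\end{theo}

Both theorems follow from one statement about arbitrary states and arbitrary windows of time. Polynomials in the $\cN(u)$ are always taken symmetrized.

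\begin{prop}\label{prop:main}
Let Assumptions~1--3 hold. Take any sequence $\epsi\to0$, any initial states and any times $t_\epsi\ge0$. Along a subsequence there are probability measures $\lambda_\tau$ on $\cP$ such that, for all polynomials $p$ and smooth real $u_i$,
\begin{equation}\label{laws}
\big\langle p(\cN(u_1),\dots,\cN(u_n))\big\rangle_{t_\epsi+\tau/\epsi}\longrightarrow\int p\big((u_1,f),\dots,(u_n,f)\big)\,\D\lambda_\tau(f),
\end{equation}
locally uniformly in $\tau\ge0$. Moreover $\lambda_\tau$ is the image of $\lambda_0$ under $S_\tau$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:kin} and~\ref{thm:steady}]
For Theorem~\ref{thm:kin} with finite $\Theta$ take $t_\epsi=0$. Then $\lambda_0$ is the point mass at $f_0$, so $\lambda_\tau$ is the point mass at $S_\tau f_0$, whatever the subsequence.

For Theorem~\ref{thm:steady} take any times $t'_\epsi\ge\tau/\epsi$ and put $t_\epsi=t'_\epsi-\tau/\epsi$. The number of electrons is conserved, so $\lambda_0$ is supported on $\{(1,f)=\bar n\}$. Now apply \eqref{relax}. Finally, Theorem~\ref{thm:steady} and \eqref{relax} extend Theorem~\ref{thm:kin} to $\Theta=\infty$.
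\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

From now on expectations are taken at time $t_\epsi+\tau/\epsi$.

\emph{Step 1: compactness.} Let $R$ be a real polynomial in the $\cN(u_i)$. By \eqref{moyal} and \eqref{local},
\begin{equation}\label{slow}
\|\delta R\|\le C\epsi,\qquad\sum_y\|[V_y,R]\|\le C .
\end{equation}
By \eqref{apriori}, $\langle R\rangle$ is Lipschitz in $\tau$, uniformly in $\epsi$. A diagonal argument gives a subsequence along which all these expectations converge locally uniformly. By \eqref{macro} the limit at each $\tau$ is a state on a commutative algebra with bounded generators. For $u>0$ we have $\Op(u)=\Op(\sqrt u)^2+\Or(\epsi)$ and $\epsi^d\tr\Op(u)\to(u,1)$. Hence $-o(1)\le\cN(u)\le(u,1)+o(1)$. The joint spectrum of the limits therefore consists of functionals $(\,\cdot\,,f)$ with $f\in\cP$. This proves \eqref{laws}.

\emph{Step 2: local equilibrium.} Fix $\Theta<\infty$, a smooth function $\varphi\ge0$ on $[0,\Theta]\times\T$, and $R$ as above. Write $R(f)$ for the corresponding polynomial in the $(u_i,f)$. Along a further subsequence the limits
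\begin{equation}\label{omega}
\omega(O)=\lim_{\epsi\to0}\int_0^\Theta\epsi^d\sum_x\varphi(\tau,\epsi x)\,\big\langle R\,\iota_x(O)R\big\rangle\,\D\tau,\qquad O\in\fA_\infty,
\end{equation}
exist. We arrange the same for the choice $\varphi=1$, $R=1$. Composed with the average over the gauge group, $\omega$ is a bounded positive functional on $\fA$. It is translation invariant by \eqref{local}. For self-adjoint $O$, \eqref{apriori}, \eqref{local} and \eqref{slow} give
\[
\epsi\frac{\D}{\D\tau}\big\langle R\,\iota_x(O)R\big\rangle=\big\langle R\,\iota_x(\delta_0O)R\big\rangle+\Or(\epsi).
\]
Integrating by parts in $\tau$ gives $\omega(\delta_0O)=0$. As $\alpha_t$ preserves $\fA_\infty$, the functional $\omega$ is stationary. Theorem~\ref{thm:rigid} applies and yields a measure $\PP$ of total mass $\omega(1)$.

\emph{Step 3: identification of $\PP$.} We claim that for smooth functions $u,u'$ on $Z$,
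\begin{equation}\label{ident}
\int(u,f)(u',f)\,\D\PP=\int_0^\Theta\!\!\int R(f)^2\int_\T\varphi(\tau,r)\,(u,f(r))\,(u',f(r))\,\D r\,\D\lambda_\tau\,\D\tau,
\end{equation}
where the pairings are over $Z$. The analogous identity with one factor is immediate from \eqref{laws} and \eqref{omega}.

By Theorem~\ref{thm:rigid}(i) and \eqref{local}, the left side of \eqref{ident} is
\begin{equation}\label{blocks}
\lim_{\ell\to\infty}\lim_{\epsi\to0}\int_0^\Theta\epsi^d\sum_x\varphi(\tau,\epsi x)\big\langle R\,\rho_x^\ell(u)\rho_x^\ell(u')R\big\rangle\,\D\tau .
\end{equation}
We replace $\ell$ by $\ell'=1/(K\epsi)$, with $K$ large and fixed. All block averages are uniformly bounded. The operators $R$ and $\rho_x^{\ell'}$ commute with all of them up to $o(1)$ as $\epsi\to0$. So the replacement changes $\langle R\,\rho_x^\ell(u)\rho_x^\ell(u')R\rangle$ by at most
\[
C\big\|(\rho_x^\ell(u)-\rho_x^{\ell'}(u))\Psi\big\|+C\big\|(\rho_x^\ell(u')-\rho_x^{\ell'}(u'))\Psi\big\|+o(1).
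\]
By \eqref{fourier} and Plancherel's formula,
\[
\epsi^d\sum_x\big\|(\rho_x^\ell(u)-\rho_x^{\ell'}(u))\Psi\big\|^2\le\sum_{K\epsi\le|q|\le2/\ell}\|\hat\rho_q(u)\Psi\|^2 .
\]
By Lemma~\ref{lem:avg} the time integral of the right side vanishes in the successive limits $\epsi\to0$, $\ell\to\infty$, $K\to\infty$.

On the other hand, \eqref{fourier} shows that
\[
\rho_x^{\ell'}(u)=\sum_{\xi\in2\pi\Z^d}\chi(\xi/K)\,\ez^{\I\xi\cdot\epsi x}\,\cN(\ez^{-\I\xi\cdot r}u)+\Or(\epsi)
\]
is a finite sum of macroscopic observables. So \eqref{laws} applies to \eqref{blocks} after the replacement. It gives the right side of \eqref{ident}, with the Fourier multiplier $\chi(\xi/K)$ applied to the two functions of $r$. As $K\to\infty$ these converge in $L^2(\T)$, and \eqref{ident} follows by dominated convergence.

\emph{Step 4: the collision term.} Let $u$ be a smooth real function on $Z$, with symbol $A$. Let $v_j$ be the one-particle operator $W_j$ at the site $0$, so that $V_j=\dG(v_j)$. Then $D_j=\dG(d_j)$ with $d_j=\int_0^\infty\zeta(s)\ez^{-\I sH}v_j\ez^{\I sH}\D s$. Put
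\[
O_u=\sum_j\dG([v_j,A])\,D_j\in\fA_\infty .
\]
For trace class $X_1,X_2$, Wick's rule gives
\[
\omega_f(\dG(X_1)\dG(X_2))=\tr(X_1F)\tr(X_2F)+\tr\big(X_1(1-F)X_2F\big).
\]
Here $\tr([v_j,A]F)=0$, because $A$ and $F$ commute. We evaluate the second trace in the Bloch representation and use $2\operatorname{Re}\int_0^\infty\zeta(s)\ez^{\I s\nu}\D s=G(\nu)$. With \eqref{rate} this gives
\begin{equation}\label{golden}
2\operatorname{Re}\omega_f(O_u)=\iint\big(u(z')-u(z)\big)w(z,z')f(z)\big(1-f(z')\big)\D z\,\D z'=(u,\cQ(f)).
\end{equation}
The kernel is smooth. Its Fourier series writes \eqref{golden} as a linear term plus a uniformly convergent sum of products as in \eqref{ident}. Theorem~\ref{thm:rigid}(ii) and Step~3 now give
\begin{equation}\label{closure}
2\operatorname{Re}\omega(O_u)=\int_0^\Theta\!\!\int R(f)^2\,\big(\varphi(\tau,\cdot)u,\cQ(f)\big)\,\D\lambda_\tau\,\D\tau .
\end{equation}

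\emph{Step 5: the equation for $\lambda_\tau$.} Let the $u_i=\varphi_i(r)u_i'(z)$ be products, and let $O=p(\cN(u_1),\dots,\cN(u_n))$ with $p$ real. Write $p_i$ for the same expression with $p$ replaced by $\partial_ip$. By \eqref{macro}, \eqref{moyal} and \eqref{local},
\begin{align*}
\delta O&=\epsi\sum_ip_i\,\cN(\mathcal Du_i)+\Or(\epsi^2),\\
\sum_j[V_{(x,j)},O]\,\iota_x(D_j)&=\epsi^d\sum_ip_i\,\varphi_i(\epsi x)\,\iota_x(O_{u_i'})+\Or(\epsi^{d+1}).
\end{align*}
Insert this in \eqref{born} and integrate against a test function of $\tau$. The error term of \eqref{born} contributes $\Or(\sqrt\epsi)$.

Every real polynomial is a difference of two squares, and every smooth real weight is a difference of two nonnegative ones. Also $R$ commutes with $\iota_x(O_{u_i'})$ up to $\Or(\epsi^d)$. So the collision terms are linear combinations of expressions \eqref{omega}, and \eqref{closure} gives their limit. The symbol $\mathcal Du_i$ is a finite sum of products of a function of $r$ and a matrix function of $k$, so the transport terms are also of the form \eqref{omega}. By Theorem~\ref{thm:rigid} only the band-diagonal part of $\mathcal Du_i$ contributes, and this part is $X\cdot\nabla u_i$ by \eqref{diag}. We obtain, in the sense of distributions,
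\begin{equation}\label{liouville}
\frac{\D}{\D\tau}\int p\,\D\lambda_\tau=\int\sum_i\partial_ip\;\big[(X\cdot\nabla u_i,f)+(u_i,\cQ(f))\big]\,\D\lambda_\tau .
\end{equation}

\emph{Step 6: uniqueness.} We use the superposition principle in $\R^\infty$ of Ambrosio and Trevisan \cite[Theorem~7.1]{AT}, in the following form. Let $(\lambda_\tau)_{\tau\in[0,\Theta]}$ be a weakly continuous family of probability measures on $\R^\infty$. Suppose it solves the continuity equation, tested with cylindrical $C^1$ functions, for a Borel vector field each of whose components is bounded. Then the $\lambda_\tau$ are the time marginals of a probability measure on integral curves of that field.

Let $(u_i)$ enumerate the products of real trigonometric monomials supported in one band. Embed $\cP$ as a compact subset of $\R^\infty$ by $f\mapsto((u_i,f))_i$. The brackets in \eqref{liouville} are bounded Borel functions on $\cP$, and we extend them by zero. By compactness, \eqref{liouville} extends from polynomials to $C^1$ functions. Almost every curve given by the principle stays in $\cP$ and is a solution of \eqref{boltz}. By Proposition~\ref{prop:kin} it is of the form $\tau\mapsto S_\tau f$. Hence $\lambda_\tau$ is the image of $\lambda_0$ under $S_\tau$.\qed

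\section{Discussion of the literature}\label{sec:lit}

Without collisions, the transport of Wigner measures along Bloch bands was derived by G\'erard, Markowich, Mauser and Poupaud \cite{GMMP}. The first order corrections were justified by Panati, Spohn and Teufel \cite{PST} and by Stiepan and Teufel \cite{ST}. Their use in transport theory is reviewed in \cite{XCN}.

For a single particle, the linear Boltzmann equation was derived by Spohn \cite{Spohn} and by Erd\H{o}s and Yau \cite{EY} in a random potential, and by Erd\H{o}s \cite{Erdos} in a phonon field. The model with independent reservoirs at each site is that of De Roeck, Fr\"ohlich and Pizzo \cite{DFP}. De Roeck, Fr\"ohlich and Schnelli \cite{DFS} treat one heavy particle in this model in an electric field, for all times. These are the closest rigorous results on dissipative transport, and for one particle they are more quantitative than ours.

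For many fermions, Davies' weak coupling limit \cite{Davies} applies at fixed volume. It requires a coupling that is weak compared with the level spacing, which is far from the case here. Chen and Sasaki \cite{CS} treat an ideal Fermi gas in a random potential, and Chen and Rodnianski \cite{CR} add a mean field. There the collisions are elastic and the collision term is linear. For fermions with a weak pair interaction, the derivation of the Boltzmann equation is studied in \cite{Hug,ESY,LS}, and \cite{ESY} reduces it to an assumed approximate quasi-freeness. We do not address that problem. Our argument takes its direction of time from the reservoirs, through \eqref{pull}. In the physics literature, the closure that we prove is used as an ansatz under the name of time-dependent generalized Gibbs ensembles \cite{LLR}. We know of no earlier derivation of \eqref{boltz}, with the Pauli factors, from the Hamiltonian dynamics of an extended Fermi gas.

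The approach of a free Fermi gas to a quasi-free state is known for initial states with decaying correlations \cite{LR,HKK,Gluza}. Theorem~\ref{thm:rigid} needs no such hypothesis, which is why it can be applied to limit states about which nothing else is known. The projection on the mass shell in its proof is borrowed from Haag--Ruelle scattering theory \cite{Ruelle}. Anticommutators of cubic operators were used by Christiansen \cite{Chr} to bound two-body density matrices.

Steps~2 and~3 of the proof of Proposition~\ref{prop:main} follow the one-block and two-block scheme of Guo, Papanicolaou and Varadhan \cite{GPV}. Nachtergaele and Yau \cite{NY} carried methods of hydrodynamic limits to quantum systems, with the classification of stationary states as a hypothesis. Lemma~\ref{lem:avg} is a many-body form of velocity averaging \cite{GLPS}, proved with a multiplier in the spirit of \cite{JLT}. The $L^1$ theory of \eqref{boltz} is classical, see for example \cite{Poupaud}.

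\section{Application: the Fermi--Dirac distribution and Ohm's law}\label{sec:ohm}

In this section we assume \eqref{kms}, $w>0$ and $0<\bar n<N$. The initial states are as in Theorem~\ref{thm:steady}.

\begin{coro}[\bf Thermalization]
If $E=-\nabla\Phi$, then for every $B$ the steady state in Theorem~\ref{thm:steady} is
\[
f_*=\big(1+\ez^{\beta(e(z)+\Phi(r)-\mu)}\big)^{-1},
\]
with $\mu$ determined by $(1,f_*)=\bar n$.
\end{coro}

\begin{proof}
The function $e+\Phi$ is constant along $X$, and $\cQ(f_*)=0$ by \eqref{kms}.
\end{proof}

Now let $E$ and $B$ be constant. The current per site is $\mathcal J=\cN(\nabla_kH)$. Let $f_{\rm eq}(z)$ be the Fermi--Dirac distribution with density $\bar n$, and put $m=f_{\rm eq}(1-f_{\rm eq})$. The linearized collision operator is
\[
(\mathcal C\xi)(z)=\int w(z,z')f_{\rm eq}(z)\big(1-f_{\rm eq}(z')\big)\big(\xi(z)-\xi(z')\big)\D z'.
\]
Its kernel is symmetric by \eqref{kms}.

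\begin{coro}[\bf Ohm's law]
With $j(E,B)=(\nabla e,f_*)$ we have
\[
\lim_{\epsi\to0}\ \limsup_{t\to\infty}\Big|\frac1t\int_0^t\langle\mathcal J\rangle_s\,\D s-j(E,B)\Big|=0 .
\]
Moreover $j(E,B)=\sigma(B)E+o(|E|)$ as $E\to0$, where $\sigma(B)E=\int m\,\xi\,\nabla e\,\D z$ and $\xi$ is the bounded solution, unique up to a constant, of
\begin{equation}\label{linresp}
m\,(B\nabla e)\cdot\nabla_k\xi+\mathcal C\xi=\beta\,m\,E\cdot\nabla e .
\end{equation}
For $E\ne0$ we have $E\cdot\sigma(B)E>0$.
\end{coro}

\begin{proof}
Since the eigenvalues are simple, $\nabla_kH=\sum_a\nabla e_a\,\pi_a+\I[H,A]$ with a smooth vector of symbols $A$. By \eqref{moyal} and \eqref{apriori}, the time average of $\langle\cN(\I[H,A])\rangle$ is $\Or(\epsi+1/t)$. Theorem~\ref{thm:steady} gives the first claim.

By uniqueness $f_*$ does not depend on $r$. The difference $v=f_*-f_{\rm eq}$ is a stationary solution of \eqref{lin} with the additional source $\beta mE\cdot\nabla e$, which has integral zero. So $\|v\|_{L^1}\le C|E|$ by \eqref{doeblin}. The loss rate in \eqref{lin} is bounded below, and integration along the flow gives $\|v\|_\infty\le C|E|$. Let $E\to0$ with $E/|E|$ convergent. Every weak-$*$ limit of $v/|E|$ has integral zero and solves the linearized equation, which for $v=m\xi$ is \eqref{linresp}. By \eqref{doeblin} this solution is unique. This gives the expansion of $j$, since $(\nabla e,f_{\rm eq})=0$.

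The first term of \eqref{linresp} is skew-adjoint in $L^2(Z)$. Hence $E\cdot\sigma(B)E=\beta^{-1}(\xi,\mathcal C\xi)$. This is positive unless $\xi$ is constant, and a constant $\xi$ would force $E\cdot\nabla e=0$ identically.
\end{proof}

For $N=J=1$, $W_1=1$ and $B=0$ the rates depend on the energies only. Then $\xi=\beta\,\tau_{\rm rel}(e)\,E\cdot\nabla e$ solves \eqref{linresp}, where
\[
\tau_{\rm rel}^{-1}=m^{-1}\int w(z,z')f_{\rm eq}(z)\big(1-f_{\rm eq}(z')\big)\D z'.
\]
We arrive at the Drude--Sommerfeld formula
\[
\sigma=\beta\int\tau_{\rm rel}(e)\,f_{\rm eq}(1-f_{\rm eq})\,\nabla e\otimes\nabla e\,\D k .
\]
In general $B$ is not restricted, so the cyclotron frequency may be any fixed multiple of the collision rate. This is the range in which $\sigma(B)$ reflects the geometry of the orbits on the Fermi surface, see \cite{DMN}.

\appendix

\section{Technical lemma}

The following lemma excludes fluctuations on scales between the lattice spacing and the mean free path. We write $\Psi=\Psi_{t_\epsi+\tau/\epsi}$.

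\begin{lemma}\label{lem:avg}
Along the subsequence chosen in Step~2 of the proof of Proposition~\ref{prop:main}, every smooth function $u$ on $Z$ satisfies
\[
\lim_{K\to\infty}\ \lim_{\ell\to\infty}\ \limsup_{\epsi\to0}\int_0^\Theta\sum_{K\epsi\le|q|\le2/\ell}\|\hat\rho_q(u)\Psi\|^2\,\D\tau=0 .
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is supported in one band $a$. All sums over $q$ run over $K\epsi\le|q|\le2/\ell$.

\emph{Preliminaries.} Let $(\Xi_i)$ be the orthonormal basis of $L^2(\BZ,\C^{N\times N})$ formed by the products of $\ez^{\I n\cdot k}$ with the matrix units. Each $\rho_x(\Xi_i)$ has norm at most one and involves at most two sites. Expanding in this basis and using Plancherel's formula gives
\begin{equation}\label{mult}
\sum_q\|\hat\rho_q(A_q)\Psi\|^2\le C\quad\text{for every family $(A_q)$ bounded in }C^\infty(\BZ).
\end{equation}
By \eqref{local} and a direct computation of $\delta_0\rho(A)$,
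\begin{equation}\label{Lq}
\delta\hat\rho_q(A)=\hat\rho_q\big(\I H(\cdot-q)A-\I AH\big)+\epsi\,\hat r_q(A).
\end{equation}
Here $\hat r_q(A)$ is the Fourier transform of operators $r_x(A)$ that are linear in $A$ and bounded by a seminorm of $A$. So it also obeys \eqref{mult}.

The Pauli principle enters as follows. For any finite set of indices $i$,
\begin{equation}\label{pauli}
\limsup_{\ell\to\infty}\ \limsup_{\epsi\to0}\int_0^\Theta\sum_i\sum_q\|\hat\rho_q(\Xi_i)\Psi\|^2\,\D\tau\le N\Theta .
\end{equation}
Indeed, the sum over $q$ is at most $\epsi^d\sum_x\|\rho_x^{\ell/2}(\Xi_i)\Psi\|^2$. Apply Theorem~\ref{thm:rigid}(i) to the functional \eqref{omega} with $\varphi=1$ and $R=1$, and use $\sum_i|(\Xi_i,F)|^2\le\int\tr F^2\,\D k\le N$.

\emph{The multiplier.} Fix $S\ge1$. For $0\le s\le S$ put
\[
\phi_q(k)=\frac{e_a(k-q)-e_a(k)}{|q|},\qquad A_{q,s}(k)=\ez^{\I s\phi_q(k)}u(a,k)\,\pi_a(k-q)\pi_a(k).
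\]
This family is bounded in $C^\infty$, with bounds depending on $S$. It satisfies
\[
\I H(\cdot-q)A_{q,s}-\I A_{q,s}H=|q|\,\partial_sA_{q,s}.
\]
Define the self-adjoint observable
\[
\mathcal G=\sum_q\frac1{|q|}\int_0^S\Big(1-\frac sS\Big)\,\hat\rho_q(A_{q,s})^*\hat\rho_q(A_{q,s})\,\D s .
\]
By \eqref{mult}, $|\langle\mathcal G\rangle|\le C_S/(K\epsi)$. By \eqref{Lq} and an integration by parts in $s$,
\begin{equation}\label{virial}
\langle\delta\mathcal G\rangle=-\sum_q\|\hat\rho_q(A_{q,0})\Psi\|^2+\frac1S\int_0^S\sum_q\|\hat\rho_q(A_{q,s})\Psi\|^2\D s+\Or\Big(\frac{C_S}K\Big).
\end{equation}

We claim that also
\begin{equation}\label{bathG}
\sum_y\|[V_y,\mathcal G]\Psi\|\le\frac{C_S}{K\epsi}.
\end{equation}
In the basis $(\Xi_i)$, $\mathcal G$ is a sum of terms $\epsi^d\sum_{x,x'}\rho_x^*\,\kappa(x-x')\rho'_{x'}$, where $\rho_x=\rho_x(\Xi_i)$ and $\rho'_x=\rho_x(\Xi_{i'})$. The convolution with $\kappa$ has norm $\|\kappa\|\le C_{S,ii'}/(K\epsi)$ on $\ell^2(\Lambda)$, with $\sum_{i,i'}C_{S,ii'}<\infty$. For each $x$ at most $2J$ of the $V_y$ fail to commute with $\rho_x$. When $V_y$ is commuted with $\rho_x^*$, the contribution to \eqref{bathG} is therefore at most
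\[
C\epsi^d\sum_x\Big\|\sum_{x'}\kappa(x-x')\rho'_{x'}\Psi\Big\|\le C\|\kappa\|,
\]
by the Cauchy--Schwarz inequality. When $V_y$ is commuted with $\rho'_{x'}$, we first move $[V_y,\rho'_{x'}]$ to the left of $\sum_x\kappa(x-x')\rho_x^*$. This costs at most $C\sup|\kappa|\le C\|\kappa\|$, because only four values of $x$ are involved. Then the same bound applies. This proves \eqref{bathG}.

Now insert \eqref{virial} and \eqref{bathG} in \eqref{apriori} and integrate over $\tau$. The boundary terms are $\Or(C_S/K)$, since $\D/\D t=\epsi\,\D/\D\tau$. We get
\begin{equation}\label{almost}
\int_0^\Theta\sum_q\|\hat\rho_q(A_{q,0})\Psi\|^2\D\tau\le\frac{C_S}K+\int_0^\Theta\frac1S\int_0^S\sum_q\|\hat\rho_q(A_{q,s})\Psi\|^2\D s\,\D\tau .
\end{equation}

\emph{The remainder.} Truncate the Fourier series of $A_{q,s}$ at $|n|\le n_0$. By the proof of \eqref{mult}, the tail contributes at most $C_S/n_0$ to the right side of \eqref{almost}. For the truncated part, the average over $s$ is at most
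\[
\|\mathcal R_q\|\sum_{i:\,|n|\le n_0}\|\hat\rho_q(\Xi_i)\Psi\|^2,\qquad\mathcal R_q=\frac1S\int_0^S|A_{q,s}\rangle\langle A_{q,s}|\,\D s ,
\]
where $\mathcal R_q$ acts on $L^2(\BZ,\C^{N\times N})$. Computing its Hilbert--Schmidt norm gives
\[
\|\mathcal R_q\|^2\le C\iint\min\big\{1,\ (S|\phi_q(k)-\phi_q(k')|)^{-2}\big\}\,\D k\,\D k'.
\]
Since $\phi_q=-(q/|q|)\cdot\nabla e_a+\Or(|q|)$, we have $\limsup_{q\to0}\|\mathcal R_q\|\le\eta(S)$, where
\[
\eta(S)^2=C\sup_{|v|=1}\iint\min\big\{1,\ (S|v\cdot(\nabla e_a(k)-\nabla e_a(k'))|)^{-2}\big\}\,\D k\,\D k'.
\]
Each $v\cdot\nabla e_a$ is analytic and not constant, so $\eta(S)\to0$ as $S\to\infty$ by Dini's theorem.

Finally $A_{q,0}=u\pi_a+\Or(1/\ell)$ in $C^\infty$, so by \eqref{mult} we may replace $A_{q,0}$ by $u$ in \eqref{almost} when $\ell\to\infty$. With \eqref{pauli} we obtain
\[
\lim_{\ell\to\infty}\limsup_{\epsi\to0}\int_0^\Theta\sum_q\|\hat\rho_q(u)\Psi\|^2\D\tau\le C_S\Big(\frac1K+\frac1{n_0}\Big)+C\,\eta(S).
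\]
Let $n_0\to\infty$, then $K\to\infty$, and then $S\to\infty$.
\end{proof}

\end{document}
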